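\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fU}{\mathcal U}
\newcommand{\fS}{\mathcal S}
\newcommand{\fs}{\mathfrak s}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cb}{\mathrm{cb}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Quasitraces and local embeddings of $C^*(\F_\infty)$]
{Quasitraces on C*-algebras which do not locally contain
$C^*(\F_\infty)$ are traces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a unital $C^*$-algebra with a non-linear 2-quasitrace
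contains every finite dimensional subspace of the full group algebra
$C^*(\F_\infty)$ almost completely isometrically. Thus exactness in
Haagerup's theorem on quasitraces can be replaced by a weaker hypothesis,
which is the weakest possible among hypotheses inherited under local
embeddings. It follows that 2-quasitraces are traces (1) on locally
reflexive unital $C^*$-algebras, and (2) on unital $C^*$-algebras with
weakly exact bidual. An $AW^*$-factor of type $II_1$ generated by an
algebra of either kind is a von Neumann algebra.
\end{abstract}

\maketitle

\section{Introduction}

By a quasitrace on a unital $C^*$-algebra $A$ we always mean a
2-quasitrace in the sense of \cite{BH}. This is a map $\tau:A\to\C$ with
the following properties:
\begin{itemize}
\item[($i$)] $0\le\tau(x^*x)=\tau(xx^*)$ for every $x\in A$;
\item[($ii$)] $\tau(a+ib)=\tau(a)+i\tau(b)$ when $a$ and $b$ are
self-adjoint;
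\item[($iii$)] the restriction of $\tau$ to any abelian $C^*$-subalgebra
is linear;
\item[($iv$)] $\tau$ extends from the upper left corner of $M_2(A)$ to a
map on $M_2(A)$ satisfying ($i$)--($iii$).
\end{itemize}
Haagerup \cite{H} proved that quasitraces are linear when $A$ is exact.
Whether any hypothesis on $A$ is needed is equivalent to Kaplansky's
problem on $AW^*$-factors of type $II_1$. This was settled in 2026 by
OpenAI \cite{OA}: there is a separable unital $C^*$-algebra which has a
normalized quasitrace but no tracial state. Blackadar and R\o rdam
\cite{BR} give an account of that construction, and record linearity for
exact algebras as the best known positive result. The purpose of this
paper is to find out how far exactness can be weakened.

Say that a $C^*$-algebra $B$ \emph{embeds locally} in $A$ if for every
finite dimensional subspace $E\subset B$ and every $\varepsilon>0$ there
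is a linear isomorphism $\phi$ of $E$ onto a subspace of $A$ with
$\|\phi\|_{\cb}\|\phi^{-1}\|_{\cb}\le1+\varepsilon$. Exactness passes from
$A$ to any such $B$. Let $C^*(\F_\infty)$ be the full $C^*$-algebra of the
free group on countably many generators. We prove (Theorem \ref{t:main}):

\smallskip
\noindent\emph{If $C^*(\F_\infty)$ does not embed locally in the unital
$C^*$-algebra $A$, then every quasitrace on $A$ is a trace.}
\smallskip

The algebra of \cite{OA} is a quotient of $C^*(\F_\infty)$, so
$C^*(\F_\infty)$ has a non-linear quasitrace. We therefore obtain the
largest class of unital $C^*$-algebras which is closed under local
embeddings and on which quasitraces are traces (Theorem \ref{t:sharp}).
This optimality statement is the only result below that depends on
\cite{OA}.

The class contains all locally reflexive algebras, and all algebras whose
bidual is weakly exact. By theorems of Kirchberg, exact algebras have both
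properties (see \cite{Oz}). Neither property implies exactness. For the
first this is a recent result of Zhao and Dong \cite{ZD}. The second holds
for every extension of an exact algebra by an exact algebra, and such
extensions need not be exact \cite{K1}.

The proof uses the $AW^*$-completions and ultraproducts developed in
Sections 3 and 4 of \cite{H}, as well as Haagerup's idea of placing an
ultraproduct of matrix algebras in the commutant of $A$. His semicircular
system is not available, because we have no norm estimates of free type.
In its place we show that a non-linear quasitrace produces $n$ projections
of total dimension $n^{1-o(1)}$ whose sum has norm $n^{o(1)}$ (Section 2).
A dimension count then forces unitaries commuting with these projections to
behave amenably (Section 3). Section 4 makes this uniform over all matrix
algebras, and Section 5 contains the operator space arguments.

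We mention some other related work. Haagerup's theorem was extended to
lower semicontinuous quasitraces on non-unital exact algebras in \cite{K2}
and \cite{BK}; Corollary \ref{c:lsc} is the corresponding extension of our
result. Other proofs of the theorem, or of its main consequences, use
random matrices \cite{HT} or selfless maps \cite{GR}, and a short proof for
finite nuclear dimension is in \cite{BW}. Pisier \cite{P2} extended the
random matrix estimate of \cite{HT} to subexponential operator spaces.
Estimates of this kind bound a sum of $d$ terms by a multiple of $\sqrt d$,
whereas any bound $d-\varepsilon$ suffices here (Remark \ref{r:crit}).
Local embeddings of $C^*(\F_\infty)$ are also studied in \cite{LLP}, for
algebras with the local lifting property. Finally, there are sufficient
conditions for linearity which are not local and are not covered by our
theorem, such as strict comparison by traces \cite{NR} and the existence of
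commuting conjugates in a generating group \cite{BG}.

\section{Non-linear quasitraces on $AW^*$-factors}

All $C^*$-tensor products are spatial, and $\tr_m$ is the normalized trace
on $M_m(\C)$. For a normalized quasitrace $\tau$ on $A$ put
$\|x\|_2=\tau(x^*x)^{1/2}$. The following facts will be used.

\begin{itemize}
\item[(Q1)] $\tau$ preserves order and extends uniquely from the upper left
corner to a quasitrace $\tau_n$ on $M_n(A)$. The normalized quasitrace
$\tau_n/n$ on $A\otimes M_n(\C)$ restricts to $\tau$ and to $\tr_n$
\cite[Corollary 3.4, Lemma 5.6]{H}.
\item[(Q2)] $\|x+y\|_2^{2/3}\le\|x\|_2^{2/3}+\|y\|_2^{2/3}$ and
$\|axb\|_2\le\|a\|\|x\|_2\|b\|$ \cite[Lemma 3.5]{H}.
\item[(Q3)] Let $A_n$ be unital $C^*$-algebras with normalized quasitraces,
and let $\fU$ be a free ultrafilter on $\N$. The quotient $\prod_\fU A_n$
of the algebra of bounded sequences by the ideal
$\{(x_n)\mid\lim_\fU\|x_n\|_2=0\}$ is a finite $AW^*$-algebra, on which the
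limit of the quasitraces is a faithful quasitrace
\cite[Proposition 4.2]{H}.
\item[(Q4)] A finite $AW^*$-factor has a unique normalized quasitrace
$\tau$. It is faithful and normal. For projections, $e\precsim f$ if and
only if $\tau(e)\le\tau(f)$, and
$\tau(e\vee f)+\tau(e\wedge f)=\tau(e)+\tau(f)$. In type $II_1$, every
number in $[0,1]$ is the value of $\tau$ on a projection (see \cite{Be},
\cite{BH}). Maximal abelian subalgebras are $W^*$-algebras on which $\tau$
is normal \cite[Proposition 3.10 and the proof of Lemma 3.9]{H}, so Borel
functional calculus is available.
\item[(Q5)] If $\tau$ is extreme in the compact convex set of normalized
quasitraces on $A$, then $\tau$ is the composition of a unital
$*$-homomorphism $\pi$ into a finite $AW^*$-factor $M$ with the quasitrace
of $M$. One can choose $\pi$ so that the image of the unit ball of $A$ is
$\|\cdot\|_2$-dense in the unit ball of $M$
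\cite[Propositions 3.2, 3.12, 4.6 and Lemma 3.11]{H}.
\end{itemize}

We call a finite $AW^*$-factor $M$ \emph{wild} if its quasitrace is not
linear. By (Q4) this means that $M$ has no tracial state. In particular $M$
is then of type $II_1$.

Let $G_j=(\Z/2\Z)^j$. For $f:G_j\to M$ and a character $\chi$ of $G_j$ put
$\hat f(\chi)=2^{-j}\sum_s\chi(s)f(s)$, and let
\[
\beta_j=\sup_f\ \min_{\chi\ne1}\|\hat f(\chi)\|_2,\qquad j\ge1,
\]
where $f$ runs over the functions whose values are self-adjoint
contractions. The next proof combines the convexity argument of
\cite[Lemma 2.1]{H} with the halving argument behind Kalton's theorem
\cite{Ka} that a quasi-Banach space of type $p>1$ is locally convex.

\begin{lem}\label{l:halving}
If $M$ is wild, then $\sum_j\beta_j^{2/3}=\infty$.
\end{lem}

\begin{proof}
Otherwise choose $j_0$ with $\sum_{j>j_0}\beta_j^{2/3}\le\frac14$, and
$r\in\N$ with $2^{j_0}r^{-1/3}\le\frac14$. Let $p\in M$ be a projection
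with $\tau(p)=1/r$, so that $M=M_r(pMp)$. The corner $pMp$ has no tracial
state. Hence $p$ is properly infinite in $M^{**}$, and so it is equivalent
to $1$ there. Write $1=v^*pv$ with $v\in M^{**}$ an isometry. By
Kaplansky's density theorem, $1$ is in the weak closure of
$\{x^*px\mid x\in M,\ \|x\|\le1\}$, and therefore in the norm closed convex
hull of this set. Using dyadic weights we find $j>j_0$ and a function $f$
from $G_j$ to the positive contractions of $M$ such that
\[
\hat f(1)\ge\tfrac34,\qquad \|f(s)\|_2\le r^{-1/2}\quad(s\in G_j).
\]
Choose $\chi\ne1$ with $\|\hat f(\chi)\|_2\le\beta_j$. The mean of $f$ over
$\ker\chi\cong G_{j-1}$ is $\hat f(1)+\hat f(\chi)$. Repeat this step with
the restriction of $f$ to $\ker\chi$, and continue until a subgroup of
order $2^{j_0}$ is reached. If $a$ is the mean of $f$ over that subgroup,
then (Q2) gives
\[
(\tfrac34)^{2/3}\le\|\hat f(1)\|_2^{2/3}\le\|a\|_2^{2/3}+\tfrac14
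\le2^{j_0}r^{-1/3}+\tfrac14\le\tfrac12,
\]
which is false.
\end{proof}

\begin{defn}
A unital $C^*$-algebra $W$ with a normalized quasitrace $\tau$ is
\emph{crowded} if for every $\alpha>0$ there are arbitrarily large $n$ and
projections $q_1,\dots,q_n\in W$ such that
\begin{equation}\label{e:crowded}
\sum_{s=1}^n\tau(q_s)\ge n^{1-\alpha},\qquad
\Big\|\sum_{s=1}^nq_s\Big\|\le n^\alpha.
\end{equation}
\end{defn}

\begin{pro}\label{p:crowded}
A wild factor contains a separable crowded unital $C^*$-subalgebra.
\end{pro}

\begin{proof}
By Lemma \ref{l:halving}, $\beta_j>j^{-2}$ for infinitely many $j$. For
such $j$ choose $f$ with $\tau(\hat f(\chi)^2)\ge j^{-4}$ for all
$\chi\ne1$. Orthogonality of characters gives
$\sum_\chi\hat f(\chi)^2=2^{-j}\sum_sf(s)^2\le1$. Let $q_\chi$ be the
spectral projection of $\hat f(\chi)^2$ for $[\frac12j^{-4},1]$. Then
$\frac12j^{-4}q_\chi\le\hat f(\chi)^2\le\frac12j^{-4}+q_\chi$, whence
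\[
\sum_\chi q_\chi\le2j^4,\qquad
\sum_\chi\tau(q_\chi)\ge\frac{2^j-1}{2j^4}.
\]
Given $\alpha$, this implies \eqref{e:crowded} with $n=2^j$ when $j$ is
large. Take the $C^*$-algebra generated by $1$ and these countably many
projections.
\end{proof}

In order to pass to ultraproducts we need to know that a wild factor is
non-linear by a definite amount. Put
\[
\Delta(x,y)=\|x+y\|_2^2+\|x-y\|_2^2-2\|x\|_2^2-2\|y\|_2^2 .
\]

\begin{pro}\label{p:gap}
Every wild factor $M$ contains self-adjoint contractions $x,y$ with
$\Delta(x,y)>10^{-42}$.
\end{pro}

\begin{proof}
Assume that there is no such pair. We claim that then
\begin{equation}\label{e:type}
\|x+y\|_2^2+\|x-y\|_2^2\le3.6\,(\|x\|_2^2+\|y\|_2^2),\qquad
x,y\in M_{\mathrm{sa}}.
\end{equation}
Put $D_x(\lambda)=\tau(1_{(\lambda,\infty)}(|x|))$, so that
$\|x\|_2^2=\int_0^\infty2\lambda D_x(\lambda)\,d\lambda$. Let $L=10^{20}$,
and for $t>0$ let
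\[
x_t=x\,1_{(t,Lt]}(|x|),\qquad y_t=y\,1_{(t,Lt]}(|y|),\qquad
b(t)=\|x_t\|_2^2+\|y_t\|_2^2 .
\]
The supremum $e$ of the supports of $x_t$ and $y_t$ satisfies
$\tau(e)\le t^{-2}b(t)$. If $e\ne0$, then $M$ contains $m\ge1/(2\tau(e))$
orthogonal projections equivalent to $e$. The orthogonal sum of $m$ copies
of the pair $(x_t/Lt,\,y_t/Lt)$ is a pair of self-adjoint contractions.
Hence $m(Lt)^{-2}\Delta(x_t,y_t)\le10^{-42}$, which gives
\begin{equation}\label{e:local}
\|x_t+y_t\|_2^2+\|x_t-y_t\|_2^2\le2.02\,b(t).
\end{equation}
This is also true if $e=0$.

Fix a sign, and put $z=x\pm y$, $z'=x_t\pm y_t$ and
$r(t)=D_x(Lt)+D_y(Lt)$. For $\lambda\ge10t$, the projection
\[
g=1_{[0,4\lambda/5]}(|z'|)\wedge1_{[0,Lt]}(|x|)\wedge1_{[0,Lt]}(|y|)
\]
satisfies $\|zg\|\le\frac45\lambda+2t\le\lambda$. Thus
$g\wedge1_{(\lambda,\infty)}(|z|)=0$, and by (Q4)
\[
D_z(\lambda)\le1-\tau(g)\le D_{z'}(\tfrac45\lambda)+r(t).
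\]
Integrate, add the inequalities for the two signs, and use \eqref{e:local}:
\[
\int_{10t}^{Lt/10}2\lambda\,(D_{x+y}(\lambda)+D_{x-y}(\lambda))\,d\lambda
\le\tfrac{25}{16}\cdot2.02\,b(t)+\tfrac1{50}(Lt)^2r(t).
\]
Now integrate over $(0,\infty)$ with respect to $dt/t$. By Tonelli's
theorem,
\[
18\log10\,(\|x+y\|_2^2+\|x-y\|_2^2)\le
\big(\tfrac{25}{16}\cdot2.02\cdot20\log10+\tfrac1{100}\big)
(\|x\|_2^2+\|y\|_2^2),
\]
and \eqref{e:type} follows.

Let $f:G_j\to M_{\mathrm{sa}}$, and let $f_0,f_1$ be its restrictions to
the two cosets of $G_{j-1}$. The Fourier coefficients of $f$ are the
elements $\frac12(\hat f_0(\chi)\pm\hat f_1(\chi))$. So \eqref{e:type} and
induction yield
\[
\sum_\chi\|\hat f(\chi)\|_2^2\le1.8^j\,2^{-j}\sum_s\|f(s)\|_2^2 .
\]
Therefore $\beta_j^2\le1.8^j/(2^j-1)$, contradicting Lemma
\ref{l:halving}.
\end{proof}

\section{An application of the standard form}

Let $Q\subset B(H)$ be a von Neumann algebra, and let $L^2(Q)$ be its
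standard form, with conjugation $J$ \cite{H1}. The commutant of $Q$ on
$L^2(Q)$ is $JQJ$. A normal state $\phi$ is represented by a unique vector
$\phi^{1/2}$ in the natural cone, and the Powers--St\o rmer inequality
\begin{equation}\label{e:PS}
\|\phi^{1/2}-\psi^{1/2}\|^2\le\|\phi-\psi\|
\end{equation}
holds. The formula $U(x)=xJxJ$ defines a representation of the unitary
group of $Q$, and $U(x)\phi^{1/2}=(x\cdot\phi)^{1/2}$, where
$(x\cdot\phi)(y)=\phi(x^*yx)$. Since the representation on $L^2(Q)$ is
normal, there are a set $I$ and an isometry
\begin{equation}\label{e:V}
V:L^2(Q)\to H\otimes\ell^2(I),\qquad Vy=(y\otimes1)V\quad(y\in Q).
\end{equation}
Consequently $V(JQJ)V^*\subset Q'\,\bar\otimes\,B(\ell^2(I))$. The passage
below between norms of sums, almost invariant states and almost central
vectors follows the pattern of \cite{C} and \cite{H2}.

\begin{lem}\label{l:CS}
If $z_1,\dots,z_n\in Q$ are unitaries and $a_1,\dots,a_n\in M_\ell(Q')$ are
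contractions, then
\[
\Big\|\frac1n\sum_sa_s(z_s\otimes1)\Big\|^2\le
2\,\Big\|\frac1n\sum_sU(z_s)\Big\|.
\]
\end{lem}

\begin{proof}
Let $Q$ act diagonally on $H\otimes\C^\ell$. Let $\xi,\eta$ be unit
vectors, let $\phi,\psi$ be their states on $Q$, and put
$t=\langle\phi^{1/2},\psi^{1/2}\rangle\ge0$. By \eqref{e:PS},
$\|\phi-\psi\|\ge2-2t$. So the support $e$ of $(\phi-\psi)_+$ satisfies
$\psi(e)+\phi(1-e)\le t$. For a contraction $a$ commuting with $e$,
\[
|\langle a\xi,\eta\rangle|\le\|e\eta\|+\|(1-e)\xi\|\le\sqrt{2t}.
\]
Replacing $\xi$ by $z_s\xi$, we get
$|\langle a_sz_s\xi,\eta\rangle|^2\le
2\langle U(z_s)\phi^{1/2},\psi^{1/2}\rangle$. Average over $s$ and apply
the Cauchy--Schwarz inequality.
\end{proof}

In the rest of this section, $N\subset B(H)$ is a unital $C^*$-algebra with
a normalized quasitrace $\tau$, and $W\subset N$ is a unital
$C^*$-subalgebra which is crowded with respect to $\tau$. We take $Q=W'$.

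\begin{pro}\label{p:amenable}
For unitaries $x_1,\dots,x_d\in N\cap Q$ and $\varepsilon>0$ there is a
unit vector $\zeta\in L^2(Q)$ with $\|U(x_i)\zeta-\zeta\|<\varepsilon$ for
all $i$.
\end{pro}

\begin{proof}
After adding copies of $1$ to the list, we may assume that $x_1=1$ and that
$d\ge2$ is a power of $2$. Put $T=\frac1d\sum_iU(x_i)$ and $\theta=\|T\|$.
By uniform convexity of Hilbert space it is enough to show that $\theta=1$.

Suppose $\theta<1$, and choose $0<\alpha<\frac14$ with
$d^{4\alpha}\theta<1$. Apply the definition of crowded with $\alpha/2$, and
add zero projections. This gives projections $q_s\in W$ satisfying
\eqref{e:crowded} with $n=d^{2L}$, for arbitrarily large $L$. Put
$m=\lceil2n^\alpha\rceil$. Since $n^{2\alpha}\theta^L=(d^{4\alpha}\theta)^L$,
we can take $L$ so large that
\begin{equation}\label{e:L}
m\le d^L,\qquad\sqrt2\,mn^\alpha\theta^L<1.
\end{equation}
Let $F\in M_n(\C)$ be the unitary Fourier matrix, and put
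\[
P=F\operatorname{diag}(q_1,\dots,q_n)F^*\in M_n(W).
\]
This is a projection with $\tau_n(P)\ge n^{1-\alpha}$, and each of its
diagonal entries equals $\frac1n\sum_sq_s$. Hence
\begin{equation}\label{e:flat}
\|P(1\otimes e_{ss})P\|=\|P_{ss}\|\le n^{\alpha-1}.
\end{equation}

Let $\Bbbk$ be the field with $d^L$ elements. Index the $d^L$ products
$x_{i_1}\cdots x_{i_L}$ as $y(t)$, $t\in\Bbbk$, so that the mean of the
$U(y(t))$ is $T^L$. Identify $\{1,\dots,n\}$ with $\Bbbk^2$, and define
unitaries
\[
Y_\kappa=\sum_{s=(s_1,s_2)}y(s_1+\kappa s_2)\otimes e_{ss}\in M_n(N),
\qquad\kappa\in\Bbbk.
\]
Let $\kappa\ne\kappa'$ and put
$z_s=y(s_1+\kappa s_2)^*y(s_1+\kappa's_2)$. The map
$s\mapsto(s_1+\kappa s_2,s_1+\kappa's_2)$ is a bijection of $\Bbbk^2$, so
$\frac1n\sum_sU(z_s)=(T^L)^*T^L$. Since $z_s$ commutes with the entries of
$P$,
\[
PY_\kappa^*Y_{\kappa'}P=\sum_sP(1\otimes e_{ss})P\,(z_s\otimes1).
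\]
By \eqref{e:flat} and Lemma \ref{l:CS}, this operator has norm at most
$\sqrt2\,n^\alpha\theta^L$.

Choose distinct $\kappa_1,\dots,\kappa_m\in\Bbbk$, and consider the row
$X=(Y_{\kappa_1}P,\dots,Y_{\kappa_m}P)$, an $n\times mn$ matrix over $N$.
Let $P^{(m)}$ be the direct sum of $m$ copies of $P$. By \eqref{e:L},
$\|X^*X-P^{(m)}\|<1$, so $X^*X$ is invertible in the corner given by
$P^{(m)}$. Then $v=X(X^*X)^{-1/2}$ is a matrix over $N$ with
$v^*v=P^{(m)}$ and $vv^*\le1_n$. It follows that
\[
2n\le m\,\tau_n(P)=\tau_{mn}(v^*v)=\tau_n(vv^*)\le n,
\]
a contradiction.
\end{proof}

\begin{cor}\label{c:commuting}
Let $B\subset N\cap Q$ be a unital $C^*$-subalgebra with a unique tracial
state $\tr$. Let $c_1,\dots,c_d\in B$, let $x_1,\dots,x_d\in B$ be
contractions, and let $h,k\in B_+$ satisfy $\tr(h^2+k^2)\le2$. Then
\[
\Big|\sum_i\tr(kc_ihx_i)\Big|\le\sup\Big\|\sum_ia_i(c_i\otimes1)\Big\|,
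\]
where the supremum is over all $\ell\in\N$ and all contractions
$a_i\in M_\ell(W)$.
\end{cor}

\begin{proof}
Write $b^\circ=Jb^*J$. The map $b\mapsto b^\circ$ is linear and reverses
products. Since $B$ is spanned by its unitaries, Proposition
\ref{p:amenable} gives a net of unit vectors $\zeta_\gamma\in L^2(Q)$ with
$\|b\zeta_\gamma-b^\circ\zeta_\gamma\|\to0$ for all $b\in B$. Every weak*
cluster point of their vector states on $B$ is tracial, so these states
converge to $\tr$. Thus $\|h^\circ\zeta_\gamma\|^2\to\tr(h^2)$,
$\|k^\circ\zeta_\gamma\|^2\to\tr(k^2)$, and
\[
\langle c_ix_i^\circ h^\circ\zeta_\gamma,k^\circ\zeta_\gamma\rangle
=\langle c_i(hx_ik)^\circ\zeta_\gamma,\zeta_\gamma\rangle
\to\tr(kc_ihx_i).
\]
Hence $|\sum_i\tr(kc_ihx_i)|\le\|\sum_ix_i^\circ c_i\|$. With $V$ as in
\eqref{e:V}, the last norm equals $\|\sum_ib_i(c_i\otimes1)\|$, where the
$b_i=Vx_i^\circ V^*$ are contractions in
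$W''\,\bar\otimes\,B(\ell^2(I))$. By Kaplansky's density theorem, the $b_i$
are strong limits of contractive finite matrices over $W$. The norm is
lower semicontinuous in the strong topology, and the result follows.
\end{proof}

\section{Ultraproducts and matrix coefficients}

\begin{defn}
A \emph{$(d,K)$-system} $\fs$ consists of $m\in\N$, contractions
$c_1,\dots,c_d\in M_m(\C)$, and positive $h,k\in M_m(\C)$ with
$\|h\|,\|k\|\le K$ and $\tr_m(h^2+k^2)\le2$. Its \emph{value} is
\[
\nu(\fs)=\sum_{i=1}^d\tr_m|kc_ih|\in[0,d].
\]
\end{defn}

The next proposition provides one $d$-tuple of unitaries which works for
matrices of all sizes. The estimate survives small perturbations in
$\|\cdot\|_2$, so it can later be transferred to a dense subalgebra.

\begin{pro}\label{p:robust}
Let $M$ be a wild factor, let $d\in\N$, and let $K,\varepsilon>0$. There
are unitaries $w_1,\dots,w_d\in M$ and $\delta>0$ such that, for every
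$(d,K)$-system $\fs$ and every $z\in M\otimes M_m(\C)$,
\[
\Big\|z-\sum_iw_i\otimes c_i\Big\|_2\le\delta\quad\Longrightarrow\quad
\|z\|\ge\nu(\fs)-\varepsilon.
\]
Here $\|\cdot\|_2$ refers to the normalized quasitrace.
\end{pro}

\begin{proof}
Put $r_n=n(n+1)$, and write $M=M_{r_n}(R_n)$ with $R_n$ a corner of $M$.
Each $R_n$ is wild. Fix a free ultrafilter $\fU$, and let
$R=\prod_\fU R_n$.

Projections in $R$ lift to sequences of projections: lift to positive
contractions $a_n$, and use $|a_n-1_{[1/2,1]}(a_n)|\le2(a_n-a_n^2)$. So any
two projections of $R$ are comparable, and $R$ is a finite $AW^*$-factor.
Proposition \ref{p:gap}, applied to each $R_n$, shows that the
parallelogram law fails in $R$. Hence $R$ is wild. By Proposition
\ref{p:crowded} it contains a separable crowded unital $C^*$-subalgebra
$W$.

Regard $M_\ell(W)$ as a corner of $M_{\ell+1}(W)$. Choose $d$-tuples of
contractions $(a_i^{(\ell)})_{i\le d}$ in $M_\ell(W)$, one for each
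$\ell\in\N$, which together are norm dense among the $d$-tuples of
contractions in $\bigcup_\ell M_\ell(W)$. Lift $a_i^{(\ell)}$ to a sequence
of contractions $a_{i,n}^{(\ell)}\in M_\ell(R_n)$. A contraction $a$ is a
corner of the unitary
\[
\tilde a=\begin{pmatrix}a&(1-aa^*)^{1/2}\\(1-a^*a)^{1/2}&-a^*\end{pmatrix}.
\]
Since $2+4+\dots+2n=r_n$, we can define unitaries
\[
w_{i,n}=\tilde a_{i,n}^{(1)}\oplus\dots\oplus\tilde a_{i,n}^{(n)}
\in M_{r_n}(R_n)=M.
\]

Suppose that the proposition is false. Then for every $n$ there are a
$(d,K)$-system $\fs_n=(m_n,(c_{i,n})_i,h_n,k_n)$ and
$z_n\in M\otimes M_{m_n}(\C)$ with
\begin{equation}\label{e:bad}
\Big\|z_n-\sum_iw_{i,n}\otimes c_{i,n}\Big\|_2\le n^{-2},\qquad
\|z_n\|<\nu(\fs_n)-\varepsilon.
\end{equation}
The algebra $N=\prod_\fU(R_n\otimes M_{m_n}(\C))$ contains $R$ and
$B=\prod_\fU M_{m_n}(\C)$ as commuting subalgebras, and its quasitrace
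extends theirs. The algebra $B$ is a finite von Neumann factor, so it has a
unique tracial state $\tr$. Let $c_i,h,k\in B$ be the classes of
$(c_{i,n})$, $(h_n)$, $(k_n)$. Then $\tr(h^2+k^2)\le2$, and
\[
\nu:=\lim_\fU\nu(\fs_n)=\sum_i\tr|kc_ih|=\sum_i\tr(kc_ihx_i)
\]
for suitable partial isometries $x_i\in B$.

Fix $\ell$, and let $n\ge\ell$. View $z_n$ as an $r_n\times r_n$ matrix
over $R_n\otimes M_{m_n}(\C)$. Let $z_n'$ be its $\ell\times\ell$ block in
the position which $a_{i,n}^{(\ell)}$ occupies in $w_{i,n}$. By
\eqref{e:bad} and (Q2), each entry of
$z_n'-\sum_ia_{i,n}^{(\ell)}\otimes c_{i,n}$ has 2-norm at most
$\sqrt{r_n}\,n^{-2}$, computed in $R_n\otimes M_{m_n}(\C)$. This bound
tends to $0$. So the bounded sequence $(z_n')$ represents
$\sum_ia_i^{(\ell)}(c_i\otimes1)\in M_\ell(N)$, and
\[
\Big\|\sum_ia_i^{(\ell)}(c_i\otimes1)\Big\|\le\lim_\fU\|z_n\|
\le\nu-\varepsilon.
\]
By density the same bound holds for all $d$-tuples of contractive matrices
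over $W$. This contradicts Corollary \ref{c:commuting}, applied in any
faithful representation of $N$.
\end{proof}

\section{Local embeddings of $C^*(\F_\infty)$}

Let $u_1,u_2,\dots$ be the generators of $C^*(\F_\infty)$. For matrices
$c_i$, the norm $\|\sum_iu_i\otimes c_i\|$ is the supremum of
$\|\sum_iX_i\otimes c_i\|$ over all unitary operators $X_i$. We first show
that, after a compression, this norm is detected by a $(d,K)$-system, with
$K$ independent of the size of the matrices. Write $\|\cdot\|_{S_1}$ and
$\|\cdot\|_{S_2}$ for the unnormalized trace norm and Hilbert--Schmidt
norm.

\begin{lem}\label{l:scales}
For $d\in\N$ and $0<\varepsilon<1$ there is $K>0$ with the following
property. If $c_1,\dots,c_d\in M_m(\C)$ and $\|\sum_iu_i\otimes c_i\|=1$,
then there are isometries $V_1,V_2:\C^{m'}\to\C^m$ and a $(d,K)$-system
with coefficients $V_2^*c_iV_1$ whose value is at least $1-\varepsilon$.
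\end{lem}

\begin{proof}
Integration over the characters of $\F_\infty$ shows that $\|c_i\|\le1$. By
polar decomposition, unit vectors $\xi,\eta\in H\otimes\C^m$ can be written
as $\xi=\sum_jT_1e_j\otimes he_j$ and $\eta=\sum_jT_2e_j\otimes ke_j$. Here
$T_1,T_2:\C^m\to H$ are contractions, $h,k\ge0$, and
$\|h\|_{S_2}=\|k\|_{S_2}=1$. For a unitary $X$ on $H$,
\[
|\langle(X\otimes c_i)\xi,\eta\rangle|
=|\mathrm{Tr}((T_2^*XT_1)^{t}\,kc_ih)|\le\|kc_ih\|_{S_1}.
\]
By compactness we can therefore choose such $h,k$ with
$\sum_i\|kc_ih\|_{S_1}\ge1$.

For $j\in\Z$ put $h_j=h\,1_{(2^j,2^{j+1}]}(h)$, and define $k_j$ in the
same way. The rank of $h_j$ is at most $4^{-j}\|h_j\|_{S_2}^2$, and
similarly for $k_j$. Estimating the trace norm by the rank times the norm,
we get
\[
\|k_lc_ih_j\|_{S_1}\le4\cdot2^{-|j-l|}(\|h_j\|_{S_2}^2+\|k_l\|_{S_2}^2).
\]
Take an integer $L\ge32d/\varepsilon$. There are $L$ partitions of $\Z$
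into intervals of length $L$, and at most $|j-l|$ of them separate $j$ from
$l$. Since $\sum_{r\in\Z}|r|2^{-|r|}=4$, there is a partition for which the
sum of $\|k_lc_ih_j\|_{S_1}$, over all $i$ and all separated pairs $(j,l)$,
is at most $32d/L\le\varepsilon$.

For an interval $I$ of this partition put $h_I=\sum_{j\in I}h_j$,
$k_I=\sum_{j\in I}k_j$ and
$s_I^2=\frac12(\|h_I\|_{S_2}^2+\|k_I\|_{S_2}^2)$. Since $\sum_Is_I^2=1$,
there is an $I$ with $s_I>0$ and
\[
\sum_i\|k_Ic_ih_I\|_{S_1}\ge(1-\varepsilon)s_I^2 .
\]
Let $m'$ be the larger of the ranks of $h_I$ and $k_I$. Choose isometries
$V_1,V_2:\C^{m'}\to\C^m$ whose ranges contain those of $h_I$ and $k_I$
respectively, and put
\[
h'=\frac{\sqrt{m'}}{s_I}V_1^*h_IV_1,\qquad
k'=\frac{\sqrt{m'}}{s_I}V_2^*k_IV_2 .
\]
Then $\tr_{m'}(h'^2+k'^2)=2$ and
$\sum_i\tr_{m'}|k'V_2^*c_iV_1h'|\ge1-\varepsilon$. The non-zero eigenvalues
of $h_I$ and $k_I$ lie in an interval $(\lambda,2^L\lambda]$, and
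$m'\lambda^2\le2s_I^2$. Hence $\|h'\|,\|k'\|\le K:=2^L\sqrt2$.
\end{proof}

We shall use the extension and factorization theorem for completely bounded
maps in the following form \cite[Chapter 8]{Pa}. A complete contraction
from a subspace of a unital $C^*$-algebra $A$ into $B(H)$ can be written as
$V_2^*\sigma(\cdot)V_1$, where $\sigma$ is a unital representation of $A$
and $V_1,V_2$ are isometries. The next lemma is an approximate version of
Pisier's linearization argument \cite{P1}.

\begin{lem}\label{l:linear}
Let $A$ be a unital $C^*$-algebra. Suppose that for all $d\in\N$ and
$\varepsilon>0$ there are unitaries $v_1,\dots,v_d\in A$ such that
\begin{equation}\label{e:max}
\Big\|\sum_{i=1}^dv_i\otimes c_i\Big\|\ge
(1-\varepsilon)\Big\|\sum_{i=1}^du_i\otimes c_i\Big\|,
\qquad m\in\N,\ c_i\in M_m(\C).
\end{equation}
Then there are unital $*$-homomorphisms $\pi_n:C^*(\F_\infty)\to A$ such
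that, for every finite dimensional subspace $E$, the map $\pi_n|_E$ is
eventually injective and $\|(\pi_n|_E)^{-1}\|_{\cb}\to1$.
\end{lem}

\begin{proof}
Apply the hypothesis with $d=n+1$ and $\varepsilon=1/(n+1)$. Put
$\pi_n(u_i)=v_{n+1}^*v_i$ for $i\le n$, and $\pi_n(u_i)=1$ for $i>n$. Let
$u_0=1$, and represent $C^*(\F_\infty)$ faithfully on $H$. By
\eqref{e:max}, the map $\pi_n(u_i)\mapsto(1-\varepsilon)u_i$,
$0\le i\le n$, is a well defined complete contraction. Write it as
$V_2^*\sigma(\cdot)V_1$. Expanding the square gives
\[
\|\sigma(\pi_n(u_i))V_1-V_2u_i\|^2=2\varepsilon,\qquad0\le i\le n.
\]
Comparing with the case $i=0$, we get
$\|\sigma(\pi_n(u_i))V_2-V_2u_i\|\le2\sqrt{2\varepsilon}$, and the same
bound follows for $u_i^*$. So the unital completely positive maps
$\theta_n=V_2^*\sigma(\cdot)V_2$ satisfy $\|\theta_n\pi_n(g)-g\|\to0$ for
every $g\in\F_\infty$. Thus $\theta_n\pi_n$ converges pointwise in norm to
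the inclusion $C^*(\F_\infty)\subset B(H)$. On a finite dimensional
subspace the convergence holds in the completely bounded norm, and the
lemma follows.
\end{proof}

We turn to obstructions to local embedding. For a discrete group $\Gamma$,
let $\lambda$ and $\rho$ be the left and right regular representations, and
let $L(\Gamma)=\lambda(\Gamma)''=\rho(\Gamma)'$. Given a unital
$C^*$-algebra $A$, let $\fS$ be the set of all compositions $\psi\circ\phi$
of normal completely positive contractions
\[
L(\Gamma)\xrightarrow{\ \phi\ }M_\ell(A^{**})\xrightarrow{\ \psi\ }
L(\Gamma),\qquad\ell\in\N,
\]
such that for all finitely supported families $(a_g)$ in $M_\ell(A)$,
\begin{equation}\label{e:min}
\Big\|\sum_g\psi(a_g)\rho(g)\Big\|\le
\Big\|\sum_ga_g\otimes g\Big\|_{M_\ell(A)\otimes C^*(\Gamma)}.
\end{equation}
The use of finite quotients in the following lemma goes back to Wassermann
\cite{W}.

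\begin{lem}\label{l:bidual}
Suppose that $C^*(\F_\infty)$ embeds locally in $A$, and that $\Gamma$ is
countable and residually finite. Then the identity map of $L(\Gamma)$ is in
the point-ultraweak closure of $\fS$.
\end{lem}

\begin{proof}
Fix $g_1=e,g_2,\dots,g_d\in\Gamma$ and $0<\varepsilon<1$. By hypothesis
there are contractions $a_1,\dots,a_d\in A$ such that
$a_i\mapsto(1-\varepsilon)u_i$ is completely contractive. Let
$\Gamma_n$ be finite quotients of $\Gamma$ whose kernels decrease to
$\{e\}$. Let $\sigma_n$ be the left translation representation of $\Gamma$
on $\ell^2(\Gamma_n)$. There are a unital representation $\pi_n$ of $A$ and
isometries $V_1,V_2$, depending on $n$, with
$V_2^*\pi_n(a_i)V_1=(1-\varepsilon)\sigma_n(g_i)$.

The unit vector $\iota=|\Gamma_n|^{-1/2}\sum_t\delta_t\otimes\delta_t$ is
fixed by $\sigma_n\otimes\sigma_n$. Put $\xi_n=(V_1\otimes1)\iota$ and
$\eta_n=(V_2\otimes1)\iota$. Then
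\[
\langle(\pi_n(a_i)\otimes\sigma_n(g_i))\xi_n,\eta_n\rangle=1-\varepsilon.
\]
So each of the vectors $(\pi_n(a_i)\otimes\sigma_n(g_i))\xi_n$ has norm at
least $1-\varepsilon$ and lies within $\sqrt{2\varepsilon}$ of $\eta_n$.
Take a weak* cluster point of the vector states of the $\xi_n$ on
$A\otimes C^*(\Gamma)$. Its GNS representation consists of commuting
representations $\pi$ of $A$ and $\sigma$ of $\Gamma$ on a Hilbert space
$H$, with a cyclic vector $\xi$ satisfying
\begin{gather*}
\langle\sigma(g)\xi,\xi\rangle=\delta_{g,e},\qquad
\|\pi(a_i)\xi\|\ge1-\varepsilon,\\
\|\sigma(g_i)\pi(a_i)\xi-\pi(a_1)\xi\|\le2\sqrt{2\varepsilon}.
\end{gather*}
Let $Q=\pi(A)'$, and let $\omega$ and $\omega_i$ be the vector functionals
of $\xi$ and $\pi(a_i)\xi$ on $Q$. Then $\omega_i\le\omega$, so
$\|\omega-\omega_i\|\le2\varepsilon$. Moreover
$\|\sigma(g_i)\cdot\omega_i-\omega_1\|\le4\sqrt{2\varepsilon}$. Hence
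$\|\sigma(g_i)\cdot\omega-\omega\|\le10\sqrt\varepsilon$. By \eqref{e:PS},
the vector $\zeta=\omega^{1/2}\in L^2(Q)$ satisfies
\begin{equation}\label{e:central}
\langle U(\sigma(g_i))\zeta,\zeta\rangle\ge1-5\sqrt\varepsilon.
\end{equation}

The subrepresentation of $\sigma$ generated by $\xi$ is the regular one,
and its translates under $\pi(A)\subset\sigma(\Gamma)'$ span a dense
subspace of $H$. So $\sigma$ is quasi-equivalent to $\lambda$, and the same
is true of its conjugate. Therefore $\lambda(g)\mapsto J\sigma(g)J$ extends
to a normal unital $*$-homomorphism $b:L(\Gamma)\to JQJ$. The formula
$S\delta_g=\sigma(g^{-1})\zeta$ defines an isometry
$S:\ell^2(\Gamma)\to L^2(Q)$ with $S\rho(g)=\sigma(g)S$. Thus
$\Phi=S^*b(\cdot)S$ is a normal unital completely positive map of
$L(\Gamma)$ into itself. We have
\[
\langle\Phi(\lambda(g))\delta_e,\delta_e\rangle=\delta_{g,e},\qquad
\langle\Phi(\lambda(g))\delta_e,\delta_g\rangle
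=\langle U(\sigma(g))\zeta,\zeta\rangle.
\]
By the first identity $\Phi$ preserves the trace, so it is contractive in
$\|\cdot\|_2$. By the second identity and \eqref{e:central},
$\|\Phi(\lambda(g_i))-\lambda(g_i)\|_2^2\le10\sqrt\varepsilon$. As
$\{g_1,\dots,g_d\}$ exhausts $\Gamma$ and $\varepsilon\to0$, the maps
$\Phi$ therefore tend to the identity pointwise in $\|\cdot\|_2$, and hence
ultraweakly.

It remains to approximate $\Phi$ by elements of $\fS$. Let $V$ be as in
\eqref{e:V}. For a subset $F\subset I$ with $\ell<\infty$ elements, let
$p_F$ be the projection onto $H\otimes\ell^2(F)$. Extend $\pi$ normally to
$M_\ell(A^{**})$, and identify $\pi(A)''$ with a direct summand of
$A^{**}$. Put
\[
\phi(x)=p_FVb(x)V^*p_F,\qquad\psi(y)=(p_FVS)^*\pi(y)(p_FVS).
\]
The contraction $p_FVS$ intertwines $\rho$ with $\sigma\otimes1$. So $\psi$
takes its values in $L(\Gamma)$ and satisfies \eqref{e:min}. Finally
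$\psi\phi\to\Phi$ point-ultraweakly as $F$ increases to $I$.
\end{proof}

A unital $C^*$-algebra $A$ is \emph{locally reflexive} if, for every finite
dimensional operator system $E\subset A^{**}$, the inclusion of $E$ is a
point-ultraweak limit of completely positive contractions $E\to A$
(\cite{EH}, \cite[Chapter 9]{BO}). A von Neumann algebra $M$ is
\emph{weakly exact} if the following holds for every closed ideal
$\mathcal J$ in a unital $C^*$-algebra $B$. Whenever a representation of
$M\otimes B$ is normal on $M$ and vanishes on $M\otimes\mathcal J$, the
induced representation of the algebraic tensor product
$M\odot(B/\mathcal J)$ is continuous for the spatial norm \cite{Oz}.

\begin{pro}\label{p:obstruction}
Let $A$ be a unital $C^*$-algebra. If $A$ is locally reflexive, or if
$A^{**}$ is weakly exact, then $C^*(\F_\infty)$ does not embed locally in
$A$.
\end{pro}

\begin{proof}
Suppose that it does, so that Lemma \ref{l:bidual} applies.

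Let $A$ be locally reflexive. Take $\Gamma=\F_2$, and let $g$ run over the
two generators and their inverses. Given $\psi\phi\in\fS$, apply local
reflexivity to an operator system containing the entries of the matrices
$\phi(\lambda(g))$. Since $\psi$ is normal, \eqref{e:min} then gives
\[
\Big\|\sum_g\psi\phi(\lambda(g))\rho(g)\Big\|
\le\Big\|\sum_g\phi(\lambda(g))\otimes g\Big\|
\le\Big\|\sum_g\lambda(g)\otimes g\Big\|=2\sqrt3,
\]
by Fell's absorption principle and Kesten's formula. By Lemma
\ref{l:bidual}, $\|\sum_g\lambda(g)\rho(g)\|\le2\sqrt3$. But $\delta_e$ is
an eigenvector of this operator with eigenvalue $4$.

Now let $A^{**}$ be weakly exact. Then so is $M_\ell(A^{**})$. By Osajda's
theorem \cite{Os} there is a finitely generated residually finite group
$\Gamma$ which is not exact. By \cite[Corollary 3]{Oz}, $L(\Gamma)$ is not
weakly exact. We obtain a contradiction by showing that it is.

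Let $\pi$ be a representation of $L(\Gamma)\otimes B$ which is normal on
$L(\Gamma)$ and vanishes on $L(\Gamma)\otimes\mathcal J$. Let $\tilde\pi$
be the induced representation of $L(\Gamma)\odot(B/\mathcal J)$. For
$\psi\phi\in\fS$, the minimal Stinespring representation of
$\pi\circ(\psi\otimes\id)$ is normal on $M_\ell(A^{**})$ and vanishes on
the ideal $M_\ell(A^{**})\otimes\mathcal J$. Weak exactness of
$M_\ell(A^{**})$ gives, for $x_i\in L(\Gamma)$ and $b_i\in B/\mathcal J$,
\[
\Big\|\tilde\pi\Big(\sum_i\psi\phi(x_i)\otimes b_i\Big)\Big\|
\le\Big\|\sum_i\phi(x_i)\otimes b_i\Big\|
\le\Big\|\sum_ix_i\otimes b_i\Big\|.
\]
By Lemma \ref{l:bidual} and normality, $\psi\phi$ can be replaced by the
identity on the left. So $L(\Gamma)$ is weakly exact.
\end{proof}

\section{The main result}

\begin{thm}\label{t:main}
Let $A$ be a unital $C^*$-algebra with a quasitrace which is not a trace.
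Then for every $d\in\N$ and $\varepsilon>0$ there are unitaries
$v_1,\dots,v_d\in A$ satisfying \eqref{e:max}, and $C^*(\F_\infty)$ embeds
locally in $A$. The local embeddings can be chosen to be restrictions of
unital $*$-homomorphisms.
\end{thm}

\begin{proof}
The tracial states form a closed convex subset of the set of normalized
quasitraces. By the Krein--Milman theorem, some extreme normalized
quasitrace is therefore not linear. Let $\pi:A\to M$ be associated with it
as in (Q5). Then $M$ is wild.

Fix $d$ and $0<\varepsilon<1$. Choose $K$ by Lemma \ref{l:scales}, and then
$w_1,\dots,w_d$ and $\delta$ by Proposition \ref{p:robust}. Each $w_j$ is
of the form $\exp(ia)$ with $a\in M_{\mathrm{sa}}$. By (Q5), $a$ is the
$\|\cdot\|_2$-limit of $\pi(a_n)$ for a bounded sequence
$a_n\in A_{\mathrm{sa}}$. By (Q2) and polynomial approximation,
$\pi(\exp(ia_n))\to w_j$ in $\|\cdot\|_2$. So there are unitaries
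$v_1,\dots,v_d\in A$ with
\[
\sum_j\|\pi(v_j)-w_j\|_2^{2/3}\le\delta^{2/3}.
\]
Let $c_1,\dots,c_d$ be matrices with $\|\sum_ju_j\otimes c_j\|=1$. Let
$\fs$ be the system given by Lemma \ref{l:scales}, with coefficients
$c_j'=V_2^*c_jV_1$. By (Q2), the element $z=\sum_j\pi(v_j)\otimes c_j'$
satisfies $\|z-\sum_jw_j\otimes c_j'\|_2\le\delta$. Hence
\[
\Big\|\sum_jv_j\otimes c_j\Big\|\ge\|z\|\ge\nu(\fs)-\varepsilon
\ge1-2\varepsilon.
\]
This is \eqref{e:max} with $2\varepsilon$ in place of $\varepsilon$. The
remaining assertions follow from Lemma \ref{l:linear}.
\end{proof}

\begin{thm}\label{t:sharp}
For a unital $C^*$-algebra $A$ the following are equivalent:
\begin{itemize}
\item[($a$)] $C^*(\F_\infty)$ does not embed locally in $A$.
\item[($b$)] On every unital $C^*$-algebra which embeds locally in $A$, all
quasitraces are traces.
\end{itemize}
\end{thm}

\begin{proof}
Local embeddability is transitive, so ($a$) implies ($b$) by Theorem
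\ref{t:main}. By \cite{OA} (see also \cite[Theorem 2.1]{BR}), some
separable unital $C^*$-algebra has a non-linear quasitrace. This algebra is
a quotient of $C^*(\F_\infty)$, so $C^*(\F_\infty)$ has a non-linear
quasitrace too. Thus ($b$) implies ($a$).
\end{proof}

\begin{cor}\label{c:lr}
Let $A$ be a unital $C^*$-algebra which is locally reflexive or has weakly
exact bidual. Then every quasitrace on $A$ is a trace.
\end{cor}

\begin{proof}
Combine Theorem \ref{t:main} and Proposition \ref{p:obstruction}.
\end{proof}

\begin{cor}
Let $A$ be a unital $C^*$-algebra in which $C^*(\F_\infty)$ does not embed
locally, for instance one as in Corollary \ref{c:lr}.
\begin{itemize}
\item[(1)] If $A$ is stably finite, then $A$ has a tracial state.
\item[(2)] If $A$ is a unital subalgebra of an $AW^*$-factor $M$ of type
$II_1$ and generates $M$ as an $AW^*$-algebra, then $M$ is a von Neumann
algebra.
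\end{itemize}
\end{cor}

\begin{proof}
We argue as in \cite[Corollaries 5.12 and 5.13]{H}. In (1), a normalized
quasitrace exists by \cite{BH}, and it is linear by Theorem \ref{t:main}.
In (2), the quasitrace of $M$ is linear on $A$. By density and continuity
\cite[Proposition 3.12, Lemmas 3.7 and 3.11]{H} it is linear on $M$. The
unit ball of $M$ is $\|\cdot\|_2$-complete \cite[Proposition 3.10]{H}, so
the GNS representation maps $M$ isomorphically onto a von Neumann algebra.
\end{proof}

The reduction from the unbounded to the unital case in the last corollary
is the usual one (cf.\ \cite[Remark 2.29]{BK}).

\begin{cor}\label{c:lsc}
Let $A$ be any $C^*$-algebra in which $C^*(\F_\infty)$ does not embed
locally. Then every lower semicontinuous 2-quasitrace
$\tau:A_+\to[0,\infty]$ is additive.
\end{cor}

\begin{proof}
First let $B\subset A$ be a $C^*$-subalgebra, and suppose that
$B^+=B\oplus\C1$ has a non-linear quasitrace. The unitaries in
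\eqref{e:max} can be multiplied by scalars so as to lie in $1+B$. The maps
$\pi_n$ of Lemma \ref{l:linear} then send the augmentation ideal of
$C^*(\F_\infty)$ into $B$. The map $x\mapsto\frac12(1-u_1)x$ embeds
$C^*(u_2,u_3,\dots)\cong C^*(\F_\infty)$ in that ideal, and it is
completely isometric, as one sees by putting $u_1=-1$. This contradicts the
hypothesis. Since bounded 2-quasitraces on $B$ extend to $B^+$
\cite[Section II]{BH}, they are all additive.

Now let $a,b\in A_+$ and $c=a+b$. Recall that $\tau$ preserves order and
that $\tau(c)\le2\tau(a)+2\tau(b)$ \cite[Section 2]{BK}. So we may assume
$\tau(c)<\infty$. Let $e_n=f_n(c)$, where $0\le f_n\le1$ is continuous,
vanishes on $[0,1/n]$, and equals $1$ on $[2/n,\infty)$. Positive
contractions in $\overline{e_nAe_n}$ are dominated by $nc$, so $\tau$ is
bounded on this subalgebra. Hence
\[
\tau(e_nce_n)=\tau(e_nae_n)+\tau(e_nbe_n).
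\]
For $x\in\{a,b,c\}$ we have $e_nxe_n\to x$ and
$\tau(e_nxe_n)=\tau(x^{1/2}e_n^2x^{1/2})\le\tau(x)$. By lower
semicontinuity $\tau(e_nxe_n)\to\tau(x)$, and so $\tau(c)=\tau(a)+\tau(b)$.
\end{proof}

\begin{rem}\label{r:crit}
($a$) For unitary matrices $c_i$ one has $\|\sum_{i=1}^du_i\otimes c_i\|=d$.
So Theorem \ref{t:main} gives the following test. Suppose there are $d$ and
$\varepsilon>0$ such that for any unitaries $v_1,\dots,v_d\in A$ one can
find unitary matrices $c_1,\dots,c_d$, of some size, with
$\|\sum_iv_i\otimes c_i\|\le d-\varepsilon$. Then all quasitraces on $A$
are traces.

($b$) Our hypothesis is optimal in the sense of Theorem \ref{t:sharp}, but
it is not necessary for an individual algebra. A von Neumann $II_1$-factor
contains $C^*(\F_\infty)$, and its quasitraces are linear. We do not know
whether every unital $C^*$-algebra with a non-linear quasitrace contains
$C^*(\F_\infty)$ as a $C^*$-subalgebra.
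\end{rem}

\end{document}
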